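# Generators for Symbolic Powers of Ideals of Nineteen or Twenty General Points of $\mathbf P^2$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R=\mathbf C[x_0,x_1,x_2]$. Distinct points $p_i\in\mathbf P^2$ and positive integers $m_i$ define a *fat point subscheme* $Z=m_1p_1+\cdots+m_rp_r$, with ideal $I=\bigcap I(p_i)^{m_i}$ and degree $\sum\binom{m_i+1}2$. If every $m_i$ equals $m$, then $Z$ is called *uniform*, and $I$ is the $m$-th symbolic power of the ideal of the points. The minimal generators of $I$ of degree $d+1$ are counted by the cokernel of the multiplication map
$$\mu_d:I_d\otimes R_1\to I_{d+1}.$$
One says that $I$ has the *maximal rank property* if each $\mu_d$ is injective or surjective.

Harbourne [H] computed the ranks of these maps for uniform $Z$ supported at $r\le9$ general points. He found that the maximal rank property holds for all $m$ exactly when $r=1,4,9$, and he proposed:

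**Conjecture 1.1:** *For $r>9$ general points and any $m>0$, the ideal of $m(p_1+\cdots+p_r)$ has the maximal rank property.*

This is known for $m\le3$ ([GM], [Id], [GI]), for $r=16$ [HHF], for even squares $r$ when $m\ge(\sqrt r-2)/4$ ([HHF] with [E2]), and for various other pairs $(r,m)$ [HR]. The Hilbert function of $I$ is known to be the expected one when $r$ is a square [E2] or $m\le42$ [D]. The recent proof of Nagata's conjecture [O] locates the initial degree of $I$ up to an error bounded in terms of $r$, but determines neither the Hilbert function nor the generators. Our main result settles both questions, for every $m$, for two nonsquare values of $r$.

**Theorem 1.2:** *Let $Z$ be a uniform fat point subscheme supported at $19$ or $20$ general points. Then $\dim I_d=\max\{0,\binom{d+2}2-\deg Z\}$ for all $d\ge0$, and $I$ has the maximal rank property. For $20$ points the same holds whenever the multiplicities differ by at most one.*

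This determines the minimal free resolution (see [HHF]). Let $\alpha$ be the least degree for which $h=\binom{\alpha+2}2-\deg Z$ is positive, and put $b=\max\{0,\alpha+2-2h\}$ and $c=\max\{0,2h-\alpha-2\}$. The resolution is
$$0\to R^{\alpha+1-h}[-\alpha-2]\oplus R^{c}[-\alpha-1]\to R^{b}[-\alpha-1]\oplus R^{h}[-\alpha]\to I\to0 .$$
For example, for $19$ general points of multiplicity $100$ it is
$$0\to R^{247}[-439]\to R^{57}[-438]\oplus R^{191}[-437]\to I\to0 .$$

We do not prove Conjecture 1.1 for any other $r$. For $r=18$ we obtain it up to an error independent of $m$:

**Theorem 1.3:** *Let $Z$ be a uniform fat point subscheme supported at $18$ general points. If $d$ is even, then $\mu_d$ has maximal rank. If $d$ is odd, then the kernel or the cokernel of $\mu_d$ has dimension at most $3$.*

Both theorems concern ranks of matrices of polynomials over $\mathbf Q$, so they hold over every algebraically closed field of characteristic zero.

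Our approach starts from the degeneration of $\mathbf P^2$ to $\mathbf P(1,1,4)$, under which the cotangent bundle splits (compare [Hac]). This turns the problem into interpolation for scalar functions. We then use the idea of [O], in the form given by Tevelev [T]: degenerate a curve so that a linear system becomes the span of the monomials in a polygon whose slopes are at our disposal. In [O] and [T] this yields an inequality, whereas we need exact ranks.

For $19$ points, the rounding errors in the polygon are absorbed by letting two groups of four points collide; such collisions go back to Evain [E1]. For $18$ and $20$ points we choose quadratic irrational slopes for which the rounding errors cancel, a phenomenon akin to that in [CLS]. For $20$ points, the few monomials left over are handled by a variant of the differential Horace method of [AH].

Section 2 collects the degenerations we use. Section 3 treats $r=19$, $20$ and $18$ in turn.

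## 2. Background on Degenerations

A *system* is a finite dimensional space $U$ of holomorphic functions on a connected open subset of $\mathbf C^2$. (In Proposition 2.2 we also allow pairs of functions.) Fix multiplicities $m_i$, and let $Z=\sum m_ip_i$ with the $p_i$ general. The *rank* of $U$ is the rank of the restriction of $U$ to $Z$. We say that $Z$ *kills* $U$ if the restriction is injective, and that $Z$ is *independent on* $U$ if it is surjective. In either case $U$ has *maximal rank*.

The rank is unchanged by shrinking the domain, changing coordinates, or multiplying by an invertible function or matrix. If bases of systems $U_q$ converge locally uniformly to a basis of $U_0$ as $q\to0$, then $\operatorname{rank}U_q\ge\operatorname{rank}U_0$ for small $q$. We say that $U$ *degenerates* to any system reached from it by a succession of such changes and limits. Thus $U$ has maximal rank if one of its degenerations does.

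Given a curve $y=0$ in local coordinates $(x,y)$, the $l$-th *row* of $U$ along the curve is
$$U_l=\{(F/y^l)|_{y=0}\ :\ F\in U,\ y^l\text{ divides }F\}.$$
Rescaling $y$ degenerates $U$ to $\bigoplus y^lU_l$.

We will often use the following consequence of the nonvanishing of Wronskians. On an $n$-dimensional space of functions of one variable, vanishing to order $k$ at a general point imposes $\min\{k,n\}$ conditions.

**Lemma 2.1:** *Put $Z_l=\sum_i\max\{0,m_i-l\}$.*

*(a) If $\dim U_l\le Z_l$ for all $l$, then $Z$ kills $U$. If $\dim U_l\ge Z_l$ for all $l$, then $Z$ is independent on $U$.*

*(b) Let $U$ be spanned by the monomials $x^uy^j$ with $(u,j)$ in a finite set $S\subset\mathbf Z^2$. Its $l$-th row along $y=1$ is spanned by those $x^u$ for which the column $\{j:(u,j)\in S\}$ has more than $l$ elements.*

**Proof:** For (a), pass to $\bigoplus y^lU_l$ and take the $p_i$ general on $y=0$. Then $\sum y^lF_l$ vanishes on $Z$ if and only if each $F_l$ vanishes to order $m_i-l$ at each $p_i$, so the remark on Wronskians applies. For (b), Vandermonde's determinant shows that the span of $n$ distinct powers of $y$ has vanishing orders $0,\dots,n-1$ at $y=1$. ◇

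For $N\ge0$ let
$$V_N=\langle x^iz^j: i,j\ge0,\ i+4j\le N\rangle .$$
If $N\equiv1\pmod4$, let $V_N'$ be obtained by omitting the monomial $xz^{(N-1)/4}$. Otherwise let $V'_N=V_N$.

**Proposition 2.2:** *(a) The system $R_d$ degenerates to $V_{2d}$.*

*(b) Let $d\ge1$. If the rank of the system of pairs $V'_{2d-1}\oplus V_{2d-1}$ falls short of maximal by at most $e$, then the kernel or the cokernel of $\mu_d$ has dimension at most $e$.*

*In particular, if all $V_N$ and $V_N'$ have maximal rank, then $I$ has the expected Hilbert function and the maximal rank property.*

**Proof:** Use affine coordinates $(x,y)$, and take rows along the conic $z=0$, where $z=y-x^2$. The $j$-th row of $R_d$ is $\mathbf C[x]_{\le2d-4j}$, which gives (a).

Let $\Omega$ be the cotangent bundle. By the Euler sequence, the restriction of $H^0(\Omega(d+1))$ to $Z$ has kernel $\ker\mu_d$, and its cokernel $H^1(\mathcal I_Z\otimes\Omega(d+1))$ contains $\operatorname{coker}\mu_d$. So for (b) it suffices to degenerate $H^0(\Omega(d+1))$ to $V'_{2d-1}\oplus V_{2d-1}$.

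The space $H^0(\Omega(n+1))$ has dimension $n(n+2)$. It consists of the triples of polynomials of degree at most $n$ with $f_0+xf_1+yf_2=0$. On the conic such a triple equals $A\cdot(x,-1,0)+B\cdot(0,x,-1)$, with $A,B\in\mathbf C[x]_{\le2n-1}$. Counting dimensions, the $j$-th row of $H^0(\Omega(d+1))$ consists of all such pairs $(A,B)$ when $n=d-2j\ge2$. When $n=1$ it is spanned by $(1,0)$, $(0,x)$ and $(x,1)$, and rescaling the first component replaces $(x,1)$ by $(0,1)$ in the limit. This proves (b).

Finally, $\dim V_N$ and $\dim V_N'$ differ by at most one. So if both have maximal rank, then $Z$ kills both or is independent on both. ◇

The next lemma allows us to deduce exact ranks from approximate ones.

**Lemma 2.3:** *Let $U$ be a system. For $\epsilon=0,1,2$, let $u_\epsilon$ be the dimension of the subspace with multiplicity at least $2m+1$ at $\epsilon$ general points and at least $2m$ at $2-\epsilon$ further general points.*

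*(a) The subspace with multiplicity at least $m$ at eight general points has dimension at most $\max\{u_0-2m,\ u_1-m,\ u_2\}$.*

*(b) We have $2u_1\le u_0+u_2$.*

*(c) If $u_0-u_1=2m+1$, then two general points of multiplicity $2m$ are independent on $U$.*

**Proof:** (a) Let $\xi,\eta$ be local coordinates and $\mathfrak m=(\xi,\eta)$. The ideals $(\xi^2-t^2,\eta^2-t^2)^m$ of four $m$-fold points have flat limit $(\xi^2,\eta^2)^m$, which contains $\mathfrak m^{2m+1}$. Replace $(\xi,\eta)$ by $(\ell,\ell+t\ell')$, for independent linear forms $\ell,\ell'$, and let $t\to0$. We obtain the further flat limit $\ell^m\mathfrak m^m+\mathfrak m^{2m+1}$. Thus four $m$-fold points specialize to a $2m$-fold point at which the form of degree $2m$ must be divisible by $\ell^m$. We do this at two general points $o_1,o_2$, with general forms $\ell_1,\ell_2$.

Let $K$ be the subspace with multiplicities at least $(2m,2m)$ at $(o_1,o_2)$, and $K'$ the one with multiplicities at least $(2m,2m+1)$. By the remark on Wronskians, the condition involving $\ell_1$ cuts $K$ down to dimension $k=\max\{u_0-m,u_1\}$ and $K'$ down to dimension $k'=\max\{u_1-m,u_2\}$. The condition involving $\ell_2$ then leaves dimension $\max\{k-m,k'\}$, as claimed.

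(b) The space $K$ has two subspaces of dimension $u_1$ meeting in dimension $u_2$.

(c) Let $U'$ be the subspace with multiplicity at least $2m$ at $o_2$. By hypothesis, every form of degree $2m$ is the leading form at the general point $o_1$ of an element of $U'$. Such elements can be chosen to vary holomorphically with $o_1$. Differentiating with respect to $o_1$ gives elements of $U'$ whose leading forms are the partial derivatives of the given ones. Inductively, all forms of degree at most $2m$ occur. Hence $2m\,o_1$ is independent on $U'$, and so also on $U$. Since $o_2$ is general too, $2m\,o_2$ is independent on $U$. ◇

The last tool is the theta function limit of [O] and [T], in the form we need.

**Lemma 2.4:** *Fix $0<\omega<1$, an integer $\rho$, and a finite sum $L=\sum n_b[b]$ of points of $\mathbf C^*$. On the elliptic curve $E=\mathbf C^*/q^{\mathbf Z}$, $0<q<1$, let $P=\zeta q^{1-\omega}$, where $|\zeta|=1$ and $\zeta$ may depend on $q$. Put $e=\deg L+\rho$, and view $H^0(E,L+\rho P)$ as a space of functions of $t\in\mathbf C^*$. Letting $q\to0$ along a subsequence, and then rescaling $t$, gives as limit a span of monomials $t^u$. This span contains every $t^u$ with $-\omega\rho<u<e-\omega\rho$, and none with $u\notin[-\omega\rho,\,e-\omega\rho]$.*

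**Proof:** The function $\vartheta(t)=\prod_{n\ge0}(1-q^nt)\prod_{n\ge1}(1-q^n/t)$ has simple zeros on $q^{\mathbf Z}$ and satisfies $\vartheta(qt)=-t^{-1}\vartheta(t)$. Put $\alpha=-\omega\rho$. Multiplication by $\vartheta(P/t)^\rho\prod\vartheta(t/b)^{n_b}$ identifies our space with the holomorphic functions $F=\sum F_ut^u$ satisfying
$$F(qt)=\gamma q^\alpha t^{-e}F(t),\qquad\text{that is,}\qquad F_{u+e}=\gamma^{-1}q^{u-\alpha}F_u .$$
Here $|\gamma|$ is nonzero and independent of $q$. We pass to a subsequence on which $\gamma$ converges and the dimension is constant.

If $e>0$, there is one basis element for each integer $u\in[\alpha,\alpha+e)$, supported on $u+e\mathbf Z$ and normalized by $F_u=1$. It tends to $t^u$, or to $t^u+\gamma^{-1}t^{u+e}$ if $u=\alpha$. If $e=0$ and $q$ is small, the only possible solutions are multiples of $t^\alpha$. If $e<0$ the space is zero.

The factor we multiplied by tends to $\prod(1-t/b)^{n_b}$, which equals $1$ at $t=0$. Replacing $t$ by $\lambda t$ and letting $\lambda\to0$ therefore leaves the stated monomials. ◇

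## 3. Main Results

By Proposition 2.2, Theorem 1.2 follows from Theorems 3.2 and 3.5 below.

### 3.1. Nineteen General Points

Let $V$ be $V_N$ or $V'_N$, let $m\ge1$, and put
$$\Delta=\tfrac12N\sqrt{19}-19m .$$
For $\epsilon=0,1,2$, let $Y_\epsilon$ consist of eleven general $m$-fold points and two general points of multiplicities $M_1,M_2\in\{2m,2m+1\}$, where $M_1+M_2=4m+\epsilon$.

**Proposition 3.1:** *(a) If $\Delta<2\epsilon$, then $Y_\epsilon$ kills $V$.*

*(b) If $\Delta>2\epsilon+2$, then $Y_\epsilon$ is independent on $V$.*

**Proof:** Set
$$a=\frac{289}{16},\qquad p=\frac{17\sqrt{19}}4,\qquad s=p-a,\qquad \omega=\frac{16(1-s)}{33},\qquad T=\frac{17N}8 .$$
Then $0<s<0.463$, $s/a<0.026$ and $0<\omega<1$. For every $l$ we have
$$\frac pa\,(T-pl)=\Delta+19(m-l).\tag{1}$$

*Step 1: a curve with two nodes.* Let $E=\mathbf C^*/q^{\mathbf Z}$, with $q$ small, and write it in Weierstrass form $v^2=f(x)$. Let $H=2[1]$ be the polar divisor of $x$. Let $\xi_1,\xi_2$ be the values of $x$ at the points $2,3\in\mathbf C^*$. The zero divisors of $x-\xi_1$ and $x-\xi_2$ are $D_1=[2]+[1/2]$ and $D_2=[3]+[1/3]$. Put
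$$D=D_1+D_2,\qquad g=(x-\xi_1)(x-\xi_2),\qquad G=z^2-g^2f .$$
The curve $G=0$ has nodes at $o_i=(\xi_i,0)$, and its normalization is $E$, via $z=gv$.

Specialize the two large points to $o_1,o_2$, and let $U\subset V$ be the subspace with multiplicity at least $M_i$ at $o_i$. In case (b) we have $N>8.7m$ and $N\ge8m+2$. The two points are then independent on $V_{N-1}\subset V$, by Hermite interpolation in each power of $z$, since $N-4l\ge2(2m+1-l)$ for $l\le2m$. So it suffices to show that eleven general $m$-fold points kill $U$ in case (a), and are independent on $U$ in case (b).

Let $U_j$ be the rows of $U$ along $G=0$, with $y=G$. Put $n=N-8j$ and
$$L_j=nH-\sum_i\max\{0,M_i-2j\}D_i,$$
except that in case (b) we put $L_j=(n-1)H-D$ for $j\ge m$. Thus $\deg L_j=2N-16j-c_j$, where $c_j=8(m-j)+2\epsilon$ for $j<m$. In case (a), $c_m=2\epsilon$ and $c_j=0$ for $j>m$. In case (b), $c_j=6$ for $j\ge m$.

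If $G^jh\in U$, then $h\in V_n$ and $h$ has multiplicity at least $M_i-2j$ at $o_i$. Hence $U_j\subset H^0(L_j)$ in case (a).

In case (b) we exhibit subspaces $W_j\subset U_j$. Recall that $H^0(kH)=\mathbf C[x]_{\le k}\oplus v\,\mathbf C[x]_{\le k-2}$.

- For $j<m$, put $g_j=\prod(x-\xi_i)^{M_i-2j}$. The polynomials $h=g_jA(x)+z(g_j/g)B(x)$ in $V_n$ give $W_j=H^0(L_j)$.
- For $j\ge m$, the polynomials $h=gA(x)+zB(x)$ with $\deg A\le n-2$ and $\deg B\le n-5$ give a space with $H^0(L_j)\subset W_j\subset H^0(L_j+H)$ and $\dim W_j\ge2n-5$.

None of these $G^jh$ involves the monomial omitted from $V'_N$, so all of them lie in $U$.

*Step 2: a section with one pole.* Let $P=\zeta q^{1-\omega}$, with $\zeta$ general on the unit circle. Choose $\varphi\in H^0(7H-2D+P)$ with a pole at $P$. We take rows along the curve $y=\varphi$, of the system $\bigoplus y^jH^0(L_j)$ in case (a) and of $\bigoplus y^jW_j$ in case (b).

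In case (a), put $\rho_l=\lfloor(2N-l)/16\rfloor-2l$. We claim that the $l$-th row is contained in $H^0(L_l+\rho_lP)$. Suppose that $(y-\varphi)^l\sum h_iy^i$ belongs to the system. Away from $P$, multiplication by $\varphi$ maps $\mathcal O(L_{j+1})$ into $\mathcal O(L_j)$, so division shows that $h_i$ is a section of $L_{l+i}$ there. At $P$, Gauss's lemma shows that each $h_i$ vanishes to order at least $l$. So $h_i\in H^0(L_{l+i}-lP)$, and $h_i\ne0$ forces $16(l+i)\le2N-l$. Hence $\sum h_i\varphi^i\in H^0(L_l+\rho_lP)$.

In case (b), put $\rho_l=\lfloor(2N-6-l)/16\rfloor-2l$. We claim that the $l$-th row contains $H^0(L_l+\rho_lP)$. If $j\ge l$ and $h\in W_j$ vanishes to order at least $l$ at $P$, then $\varphi^ih\in H^0(L_{j-i})$ for $1\le i\le l$. So $(y-\varphi)^ly^{j-l}h$ belongs to the system, and $\varphi^{j-l}h$ belongs to its $l$-th row. Taking $j=l$, the row contains $H^0(L_l-lP)$.

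Now let $l<j\le\rho_l+2l$. Then $\dim W_j>l$. For $j\ge m$ this follows from $\dim W_j\ge2N-16j-5$, and for $j<m$ from $\deg L_j\ge2N-16m+4>m$. As $P$ is general, some $h\in W_j$ has order exactly $l$ at $P$. Then $\varphi^{j-l}h$ is a section of $L_l+(j-2l)P$ but not of $L_l+(j-2l-1)P$. These sections and $H^0(L_l-lP)$ together span a space containing $H^0(L_l+\rho_lP)$, which proves the claim.

*Step 3: monomials.* It now suffices to treat the system $\bigoplus y^lH^0(L_l+\rho_lP)$. Put
$$\bar\rho_l=\frac{2N-33l}{16}-\lambda,$$
with $\lambda=0$ in case (a) and $\lambda=21/16$ in case (b). Then $\rho_l\le\bar\rho_l$ in case (a), and $\rho_l\ge\bar\rho_l$ in case (b).

Apply Lemma 2.4 to all the rows at once, and replace $y$ by $y/t$. The limit is spanned by monomials $t^uy^l$. Put
$$A_l=-\omega\bar\rho_l-l,\qquad B_l=(1-\omega)\bar\rho_l+2N-17l-c_l .$$
In case (a), every monomial in the limit has $A_l\le u\le B_l$. In case (b), every monomial with $l\ge0$ and $A_l<u<B_l$ occurs.

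We have $A_j=A_0-sj$ and
$$B_{j+l}-A_j=T-\lambda-c_{j+l}-aj-pl.\tag{2}$$
Since $c_j-c_{j+1}\le8$, the right side of (2) is decreasing in $j$ and in $l$. Let $n_l$ be the number of columns with more than $l$ elements. By Lemma 2.1 we must compare $n_l$ with $11\max\{0,m-l\}$.

In case (a), such a column $u$ satisfies $A_j\le u\le B_{j+l}$ for some $j\ge0$, and (2) gives $aj\le T-pl$. So $u$ lies between $A_0-s(T-pl)/a$ and $B_l$. If $n_l>0$, then by (1)
$$n_l\le\Delta+19(m-l)-c_l+1 .$$
The right side is less than $11(m-l)+1$ for $l\le m$, and is negative for $l>m$. This proves (a).

In case (b), fix $l<m$. By (1) we have $T>pm$, so for $j=m-1-l$ the right side of (2) exceeds $p-\lambda-12>1$. Let $J\ge m-1-l$ be the largest $j$ for which it exceeds $1$. Then $c_{J+1+l}=6$, and so
$$a(J+1)\ge T-\lambda-7-pl .$$
The intervals $(A_j,B_{j+l})$, $0\le j\le J$, have length greater than $1>s$, so their union is $(A_J,B_l)$. Every integer in this union gives a column with more than $l$ elements. Therefore
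$$n_l\ge B_l-A_J-1\ge\frac pa(T-pl)-c_l-\Bigl(\frac pa\lambda+1+s+\frac{7s}a\Bigr).$$
The expression in parentheses is less than $1.026\cdot\frac{21}{16}+1.463+0.182<3$. By (1),
$$n_l>11(m-l)+\Delta-2\epsilon-3>11(m-l)-1,$$
which proves (b). ◇

The proof needs $s>0$, that is, $19>289/16$. This is why it does not apply to fewer points.

**Theorem 3.2:** *For $19$ general $m$-fold points, every $V_N$ and every $V'_N$ has maximal rank.*

**Proof:** Let $\chi=\dim V-19\binom{m+1}2$. Apply Lemma 2.3 to the subspace of $V$ with eleven general $m$-fold points. It suffices to show that
$$\max\{u_0-2m,\ u_1-m,\ u_2\}\le\max\{\chi,0\}.\tag{3}$$
Note that $u_0=\chi+2m$ whenever $Y_0$ is independent on $V$. Note also that $\Delta$ is never $0$, $2$ or $4$.

If $\Delta>4$, then $Y_1$, and hence $Y_0$, is independent on $V$. So $u_0=\chi+2m$ and $u_2\le u_1=\chi-1$, and (3) holds.

If $2<\Delta<4$, then $u_0=\chi+2m$ and $u_2=0$. Lemma 2.3(b) gives $u_1-m\le\chi/2$, and (3) holds.

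If $\Delta<2$, then $u_1=u_2=0$, so $u_0\le2m+1$. Thus (3) holds unless $u_0=2m+1$. In that case $\Delta>0$ by Proposition 3.1(a), so $V\supset V_{8m}$. For $l<m$, the $l$-th row of $V_{8m}$ along $z=x^8$ has dimension
$$\dim V_{8(m-l)}-\dim V_{8(m-l-1)}=16(m-l)-2\ge11(m-l).$$
So the eleven points are independent on $V$, and by Lemma 2.3(c) so is $Y_0$. Hence $u_0=\chi+2m$, and (3) holds again. ◇

### 3.2. Twenty General Points

The first lemma serves for both $r=20$ and $r=18$, which correspond to $k=1$ and $k=2$. We now define $s$ and $p$ by
$$p=s+16,\qquad \frac1s-\frac1p=k,\qquad s>0 .$$
Thus $s=\sqrt{80}-8$ for $k=1$, and $s=\sqrt{72}-8$ for $k=2$. For real $\beta$ let
$$T_k(\beta)=\langle x^uy^l:0\le l<ku,\ u+pl\le\beta\rangle .$$

**Lemma 3.3:** *Let $N\ge2$ and $\beta=p(N-1)/8$.*

*(a) The system $V_N$ degenerates to $T_k(\beta)\oplus J$. Here $\dim J=1,2,1$ for $N\equiv0,1,2\pmod8$ respectively, and $J=0$ otherwise. For $k=1$ the three nonzero spaces $J$ are $\langle x^{-1}\rangle$, $\langle1,xy\rangle$ and $\langle1\rangle$.*

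*(b) If $N\equiv1\pmod8$, then $V_N'$ degenerates to $T_k(\beta)\oplus\langle1\rangle$.*

*(c) If $N\equiv5\pmod8$ and $k=1$, then $V'_N$ degenerates to the span of the monomials of $T_1(\beta)$ other than $x$.*

**Proof:** Let $\sigma\in\{1,2\}$ be congruent to $N$ modulo $2$. Let $\theta=(4-s)/8$, an irrational number between $3/8$ and $1/2$. For small $q>0$ put $\eta=q^{1-\theta}$ and $\eta'=q^\theta$. With $C_i$ the Catalan numbers, define near $|x|=1$
$$\psi(x)=\sum_{i\ge1}C_{i-1}(\eta x^{-1}+\eta'x)^i .$$
Then $\psi^2-\psi+\eta x^{-1}+\eta'x=0$. So $z=x^\sigma\psi$ is a smooth branch of the curve
$$G=z^2-x^\sigma z+\eta x^{2\sigma-1}+\eta'x^{2\sigma+1}=0 .$$
Division by $G$ gives $V_N=\bigoplus_jG^j(\mathbf C[x]_{\le n}\oplus z\,\mathbf C[x]_{\le n-4})$, where $n=N-8j$. The $j$-th row of $V_N$ along the branch is therefore spanned by
$$1,x,\dots,x^n\qquad\text{and}\qquad x^i\psi\quad(\sigma\le i\le\sigma+n-4).$$

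We compute the limit of this row as $q\to0$, for $n\ge3$. For $i\ge1$, the coefficient of $x^{-i}$ in $\psi$ is asymptotic to $C_{i-1}\eta^i$, and is at most $2(8\eta)^i$ for small $q$. The same holds for $x^i$, with $\eta'$ in place of $\eta$. Form the matrix of the coefficients of $x^u$, for $u\notin[0,n]$, in the $n-3$ functions $x^i\psi$.

A maximal minor using $b$ negative and $b'=n-3-b$ positive exponents $u$ is
$$O\bigl(\eta^{b(b+\sigma)}\,\eta'^{\,b'(b'+4-\sigma)}\bigr).\tag{4}$$
This order can be reached only for the exponents $-b,\dots,-1$ and $n+1,\dots,n+b'$, and only by terms matching the negative exponents with the $b$ smallest values of $i$. Each step by which an exponent moves outward contributes a further factor $8\eta$ or $8\eta'$ to the bound. For the stated exponents the leading coefficient is, up to sign,
$$\det(C_{\sigma+i+i'})_{0\le i,i'<b}\cdot\det(C_{4-\sigma+i+i'})_{0\le i,i'<b'} .$$
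This is nonzero, because the Catalan numbers are the moments of a positive density on $(0,4)$.

Put $\nu=n-1$. The exponent of $q$ in (4) is $(b+\sigma/2-\theta\nu)^2$ plus a term independent of $b$. Its unique minimum is at $b=\lfloor\theta\nu+(1-\sigma)/2\rfloor$, which lies in $[0,n-3]$. By Cramer's rule, the row converges to $\langle x^{-b},\dots,x^{n+b'}\rangle$ for this $b$.

Now multiply the $j$-th row by $x^{(n-\sigma)/2}$, for every $j$. This amounts to a change of coordinates and a multiplication by a monomial. For $n\ge3$ the exponents become the $2\nu$ integers in $(s\nu/8,\ p\nu/8)$. Thus, with $\gamma=(N-1)/8$, the system $V_N$ degenerates to the span of the $x^uy^j$ with
$$j\ge0,\qquad s(\gamma-j)<u<p(\gamma-j),\tag{5}$$
together with a few further monomials in the last row when that row has $n\le2$. These have $u=-1$ if $n=0$, $u=0$ and $u=1$ if $n=1$, and $u=0$ if $n=2$.

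In (5), the column $u\ge1$ consists of the $j\ge0$ with $\gamma-u/s<j<\gamma-u/p$. This interval has irrational endpoints and length $ku$. So the column has more than $l$ elements exactly when $l<ku$ and $u+pl\le\beta$. Part (a) now follows from Lemma 2.1(b). For (b), the last row is $\langle1\rangle$ instead of $\langle1,x\rangle$.

For (c), the map $F\mapsto x^NF(1/x,z/x^4)$ allows us to omit $z^{(N-1)/4}$ instead of $xz^{(N-1)/4}$. The last row is then $\langle1,\dots,x^5,x^2\psi\rangle$. Since $\theta<3/7$ for $k=1$, we have $\eta^3=o(\eta'^4)$, so this row tends to $\langle1,\dots,x^6\rangle$. After multiplication by $x^2$, the only point of (5) that is lost is the single point of the column $u=1$. ◇

Take $k=1$, and put $\tau=p+1=9+\sqrt{80}$. Then
$$(1+\tau)(1+\tau^{-1})=20,\qquad 1+\tau<19 .$$
Let $\Lambda(w)=\langle X^iY^j:i,j\ge0,\ i+\tau j\le w\rangle$, a system invariant under translations. In the coordinates $X=x$, $Y=xy$ we have $T_1(\beta)=X\Lambda(\beta-1)$.

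**Lemma 3.4:** *Let $Z$ consist of $20$ general points, with $m_1=m\ge2$ and every $m_i\in\{m-1,m\}$. For real $w$ and integers $\kappa\ge1$ and $0\le e\le m$, the system*
$$U=X^\kappa\Lambda(w)\oplus\mathbf C[Y]_{<e}$$
*has maximal rank.*

**Proof:** Put $t=XY-1$ and $w_l=w-l(1+\tau)$. The elements of $\Lambda(w)$ divisible by $t^l$ form the space $t^l\Lambda(w_l)$. So the $l$-th row along $t=0$ is zero if $w_l<0$. Otherwise it is spanned by the $Y^j$ with $-w_l\le j\le w_l/\tau$, and has dimension
$$n_l=\lfloor w_l\rfloor+\lfloor w_l/\tau\rfloor+1 .$$
Let $\delta=(1+\tau^{-1})w-Z_0$. For $l<m$ we have $Z_l=Z_0-20l\ge1$ and $(1+\tau^{-1})w_l=Z_l+\delta$. Hence
$$\delta-1<n_l-Z_l\le\delta+1\qquad(l<m,\ w_l\ge0).\tag{6}$$
If $\delta\ge0$, then $Z$ is independent on $\Lambda(w)$ by Lemma 2.1, and hence on $U$.

Assume $\delta<0$. Then $w_m<0$ and $n_l\le Z_l$ for all $l$, so $Z$ kills $\Lambda(w)$. It suffices to show that $Z$ kills $U$ when $e\le\deg Z-\dim\Lambda(w)$, since for larger $e$ a subsystem of $U$ then restricts bijectively to $Z$.

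Call $l<m$ *deficient* if $n_l<Z_l$. There are at least $e$ deficient values of $l$. Indeed, if $\delta\ge-1$, then (6) applies to every $l<m$ and gives $n_l\ge Z_l-1$. If $\delta<-1$, all $m$ values are deficient.

*Claim.* Let $p_1$ be the point $X=Y=1$. There are points $p_2,\dots,p_{20}$ off the line $X=1$ such that no nonzero $g\in\Lambda(w)$ has all of the following properties:

- $g$ has multiplicity at least $m_i$ at $p_i$ for $i\ge2$;
- $g$ has multiplicity at least $m-1$ at $p_1$;
- the form of degree $m-1$ of $g$ at $p_1$ is divisible by $(X-1)^{m-e}$.

To prove this, take distinct points $p_2,\dots,p_{20}$ on $t=0$, and let $K\subset\Lambda(w)$ be the subspace with the first property. Write elements of $\Lambda(w)$ as $\sum_{j\in\mathbf Z}Y^jg_j(t)$. Move the points by $(X,Y)\mapsto(X/\lambda,\lambda Y)$. As $\lambda\to0$, the subspace tends to the span $K_0$ of the terms $Y^jg_j(t)$ of largest $j$ in elements of $K$. It suffices to show that no nonzero element of $K_0$ has the last two properties.

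Let $0\ne g\in K$ have largest exponent $j$, and order $l$ along $t=0$; necessarily $l<m$. The coefficient of $t^l$ in $g$ is a nonzero Laurent polynomial with exponents in $[-w_l,j]$. It has at least $Z_l-(m-l)$ zeros in $\mathbf C^*$, counted with multiplicity. Hence
$$j\ge b_l:=Z_l-(m-l)-\lfloor w_l\rfloor .$$
The $b_l$ are nonincreasing, because $1+\tau<19$. They are nonnegative, because
$$b_l>\frac{Z_l}{1+\tau}-(m-l)>-1 .$$
Since $j\ge0$, each monomial $Y^jt^{l'}$ occurring in $Y^jg_j(t)$ has $j\le w_{l'}/\tau$, and in particular $l'<m$. It also has $l'\ge l$, so $j\ge b_{l'}$. Therefore
$$K_0\subset\bigoplus_{w_l\ge0}t^l\,\langle Y^j:b_l\le j\le w_l/\tau\rangle .$$
The $l$-th summand involves $\max\{0,\,m-l+n_l-Z_l\}$ consecutive powers of $Y$.

Consider a nonzero element of the right side with multiplicity at least $m-1$ at $p_1$. Its deficient components vanish, and its other components are scalar multiples of $t^lY^{b_l}(Y-1)^{m-1-l}$. So its form of degree $m-1$ in $t$ and $Y-1$ is nonzero and has at most $m-e$ terms. By Vandermonde's determinant, it is not divisible by the $(m-e)$-th power of $t-(Y-1)$, which is the linear part of $X-1$. This proves the claim.

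Now put $\xi=X-1$ and $\eta=Y-1$, and suppose that $Z$ does not kill $U$. Translating $U$, we find for each small $\lambda\ne0$ a nonzero
$$F=(\xi-\lambda)^\kappa g+h(\eta),\qquad g\in\Lambda(w),\quad\deg h<e,$$
with multiplicity at least $m_i$ at each of the points $p_i$ of the claim. Write $g=\sum a_j(\xi)\eta^j$.

As $e\le m$, the coefficient of $\eta^j$ in $h$ is $-(-\lambda)^\kappa a_j(0)$ for $j<e$. So $g\ne0$. Normalizing and passing to a sequence $\lambda\to0$, we get $g\to g^*\ne0$ and $h\to0$. Thus $g^*$ has the first property of the claim.

Next, $\partial_\xi F$ has multiplicity at least $m-1$ at $p_1$, and hence so does $\kappa g+(\xi-\lambda)\partial_\xi g$. In the limit the same is true of $(\kappa+\xi\partial_\xi)g^*$, and therefore of $g^*$. This is the second property.

Finally, for $e\le j<m$ the polynomial $(\xi-\lambda)^\kappa a_j$ is divisible by $\xi^{m-j}$, and hence so is $a_j$. So the form of degree $m-1$ of $g^*$ involves only powers $\eta^j$ with $j<e$, and is divisible by $\xi^{m-e}$. This contradicts the claim. ◇

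**Theorem 3.5:** *For $20$ general points whose multiplicities differ by at most one, every $V_N$ and every $V'_N$ has maximal rank.*

**Proof:** Every system has maximal rank for general simple points, so we may assume that the largest multiplicity is $m\ge2$. The cases $N\le1$ are trivial.

Except in case (c) of Lemma 3.3, the limit given by that lemma is, up to a monomial factor, one of
$$\Lambda(w),\qquad X\Lambda(w)\oplus\langle1\rangle,\qquad X\Lambda(w)\oplus\langle1,Y\rangle,\qquad X^2\Lambda(w)\oplus\langle1\rangle .$$
All of these have maximal rank by Lemma 3.4.

In case (c) the limit is, up to a monomial factor, the subspace of $\Lambda(w)$ vanishing at the origin. By translation invariance we may regard the origin as one more general simple point. Imposing a general simple point preserves maximal rank. ◇

### 3.3. Eighteen General Points

**Proof of Theorem 1.3:** Take $k=2$. Then $p^2=16p+8$, so that $2(1+p)^2=18(1+2p)$. We first show that every $T_2(\beta)$ has maximal rank for $18$ general $m$-fold points.

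On each diagonal $u-l=i$, the exponents of $T_2(\beta)$ form an interval. It starts at $(i,0)$ if $i\ge1$, and at $(1-i,1-2i)$ if $i\le0$. Hence the elements divisible by $(xy-1)^l$ form the space $(xy-1)^lT_2(\beta_l)$, where $\beta_l=\beta-l(1+p)$. The dimension $n_l$ of the $l$-th row along $xy=1$ is the number of nonempty diagonals of $T_2(\beta_l)$. It is zero if $\beta_l<0$, and otherwise
$$n_l=\lfloor\beta_l\rfloor+\Bigl\lfloor\frac{\beta_l+p}{1+2p}\Bigr\rfloor .$$
The sum of the two arguments drops by exactly $18$ when $l$ increases by one. Write this sum as $18(m-l)+\delta$. For $\beta_l\ge0$ we get
$$\delta-2<n_l-18(m-l)\le\delta .$$
If $\delta<1$, then $n_l\le Z_l$ for all $l$. If $\delta\ge1$, then $\beta_l>0$ and $n_l\ge Z_l$ for all $l<m$. In both cases Lemma 2.1 gives maximal rank.

The cases $d\le1$ are trivial, so let $N=2d-1\ge3$, and apply Lemma 3.3.

- If $d$ is even, then $V'_N=V_N$ degenerates to $T_2(\beta)$. So $V'_N\oplus V_N$ has maximal rank.
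- If $N\equiv5\pmod8$, then $V_N$ has maximal rank and $V_N'$ is a hyperplane in it. So the rank of $V'_N\oplus V_N$ falls short by at most $1$.
- If $N\equiv1\pmod8$, then $V'_N\oplus V_N$ has a degeneration containing $T_2(\beta)\oplus T_2(\beta)$ with codimension $3$. So its rank falls short by at most $3$.

Proposition 2.2(b) completes the proof. ◇
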